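\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ep}{\mathcal{E}'}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cl}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\env}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tint}[1]{\tau_{\mathrm{int},#1}}
\newcommand{\texp}{\tau_{\mathrm{exp}}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
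\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\diam}{diam}

\title{Critical Slowing-Down of the Chayes--Machta Algorithm near $q=1$\\[3mm]
\large\bf Rigorous Upper Bounds in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove upper bounds on the autocorrelation times of the Chayes--Machta
dynamics for the critical random-cluster model on the $L\times L$ torus, for
all cluster weights $q$ in an interval $[1,q_0]$ with $q_0>1$. The relaxation
time is at most $L^{K_0(q-1)}$, where $K_0$ is an absolute constant. The dynamic
critical exponent is therefore continuous at $q=1$, and the Ossola--Sokal
conjecture $z\ge\beta/\nu$ is false on an interval of $q$. For the bond number
and the nearest-neighbor connectivity we prove more: their integrated
autocorrelation times are bounded uniformly in $L$, so that $z_{\rm int}=0$
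exactly. This decides, for $q$ near $1$, between the two scenarios left open by
the simulations of Garoni, Ossola, Polin and Sokal. The proof switches on the
cluster weight one length scale at a time.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec.intro}

A Monte Carlo algorithm run at a critical point usually needs of order $L^z$
sweeps to decorrelate on a lattice of side $L$. For local updates of a spin
model, the dynamic critical exponent $z$ is typically close to $2$. The cluster
algorithm of Swendsen and Wang (SW) \cite{SW} does far better for the Potts
ferromagnet, and Chayes and Machta (CM) \cite{CM} extended it to the
Fortuin--Kasteleyn random-cluster model \cite{Grimmett} with any real $q\ge1$.
At $q=1$ the CM algorithm draws independent samples of bond percolation. It thus
gives a continuous family of dynamics that starts from one with no slowing-down,
and one would like to know how $z(q)$ leaves the value $0$.

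Two lower bounds in terms of static exponents have guided the subject. The first
is the theorem of Li and Sokal \cite{LS} that $z\ge\alpha/\nu$. It says nothing
when $\alpha<0$, which in two dimensions is the range $q<2$. The second is a
conjecture of Ossola and Sokal \cite{OS}, prompted by an observation of
Coddington and Baillie \cite{CB}. It asserts that
\begin{equation}\label{eq.OS}
 \tau\;\ge\;\mathrm{const}\times L^d/C_1 ,
\end{equation}
where $\tau$ is the autocorrelation time and $C_1$ is the mean size of the
largest cluster. In terms of exponents this reads $z\ge\beta/\nu$.

Garoni, Ossola, Polin and Sokal \cite{GOPS} (see also \cite{Deng}) tested both
bounds by simulating the CM dynamics on the square lattice. In their preferred
fits, the autocorrelation time of the energy-like observable $\Ep$ stays bounded
for $q\lesssim1.6$, and \eqref{eq.OS} fails for $q\lesssim1.95$. They pointed out
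that \eqref{eq.OS} is trivially false at $q=1$, so that it must fail nearby if
$z(q)$ is continuous. But they could not exclude a second scenario, in which
$z=\beta/\nu$ for all $q$ slightly above $1$ and only the amplitude vanishes as
$q\downarrow1$. Their data, which reach $L=1024$, fit both.

Rigorous upper bounds have been much too weak to settle the matter. At the
planar critical point, polynomial bounds are known for $q=2$ and $q=3$
\cite{LubetzkySly,GL1,GJ}. For noninteger $q\in(1,4)$ the best published bound
that we know of is $L^{O(\log L)}$, due to Gheissari and Lubetzky \cite{GL2}. All
these results concern local dynamics. They pass to cluster dynamics through
comparison inequalities \cite{Ullrich,BS} that lose a power of the volume, so
that even an optimal local bound would not give a small exponent. Nearly sharp
results for the critical CM dynamics with $1<q<2$ are available on the complete
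graph \cite{BSZ}. Recent preprints identify the static exponents on the square
lattice \cite{OpenAI,Pei}, but do not address the dynamics; we make no use of them.

Here we work directly with the CM dynamics on the torus $(\Z/L\Z)^2$, $L\ge16$,
at the critical point $p=\sqrt q/(1+\sqrt q)$ \cite{BDC}. The notation in the
following statements is recalled in Section~\ref{sec.alg}.

\begin{theorem}\label{thm.gap}
There are absolute constants $q_0>1$ and $K_0<\infty$ such that, for
$1\le q\le q_0$, the spectral gap of the CM dynamics satisfies
\[
 \gamma\;\ge\;L^{-K_0(q-1)} .
\]
Hence $\texp$, and $\tint{h}$ for every observable $h$, are at most $L^{K_0(q-1)}$.
\end{theorem}

\begin{corollary}\label{cor.OS}
There are absolute constants $q_1>1$, $c>0$ and $K<\infty$ such that
$\gamma^{-1}C_1/L^2\le KL^{-c}$ for $1\le q\le q_1$. For these $q$, the
Ossola--Sokal conjecture fails by a power of $L$, whichever autocorrelation time
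is used in \eqref{eq.OS}.
\end{corollary}

For energy-like observables there is no critical slowing-down at all.

\begin{theorem}\label{thm.int}
There are absolute constants $q_0>1$ and $K<\infty$ such that, for
$1\le q\le q_0$, the bond number $\N$ and the nearest-neighbor connectivity $\Ep$
satisfy
\[
 \tint{\N}\;\le\;\tfrac12+K(q-1),\qquad \tint{\Ep}\;\le\;K .
\]
Moreover, every sum $h\in\HH_R$ of local functions of range $R$ satisfies
\begin{equation}\label{eq.local}
 \bigl(\tint{h}-\tfrac12\bigr)\var h\;\le\;K(q-1)R^4L^2 .
\end{equation}
\end{theorem}

So near $q=1$ the first scenario of \cite{GOPS} is correct and the second is
not (see Table~\ref{tab.summary}). Two limitations should be kept in mind. Our
$q_0$ is a small constant that we have not computed, and we do not claim that it
reaches the values simulated in \cite{GOPS}. Also, we do not prove that $\texp$
itself is bounded.

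\begin{table}[t]
\centering
\begin{tabular}{|c||c|c|c|}\hline
 & Simulations \cite{GOPS} & Earlier bound \cite{GL2} & This paper\\
 & ($q=1.25$) & ($1<q\le4$) & ($1<q\le q_0$)\\ \hline\hline
$\texp$ & $\approx\tint{\Ep}$ & $L^{O(\log L)}$ & $\le L^{K_0(q-1)}$\\
$\tint{\Ep}$ & bounded, or $\sim L^{\beta/\nu}$ & $L^{O(\log L)}$ & bounded\\ \hline
\end{tabular}
\caption{Autocorrelation times of the critical CM dynamics in two dimensions.}
\label{tab.summary}
\end{table}

The idea of the proof is as follows. A CM step freezes each cluster with
probability $(q-1)/q$ and resamples the rest. We must bound the fraction of the
variance of an observable that the frozen clusters explain. We reveal them from
the largest to the smallest. Once those of diameter larger than $r$ are known,
the conditional law is a random-cluster model on an irregular subgraph, in which
only clusters smaller than $r$ carry the weight $q$. Our main static result
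(Proposition~\ref{prop.mix}) is that this truncated model decorrelates beyond
distance $O(r)$, uniformly in the subgraph. It follows that each dyadic scale
explains only a fraction $O(q-1)$ of the remaining variance. For the energy, the
part explained by scale $r$ also decays as a power of $r$.

Several general ideas are borrowed. Following the variance under a gradual
revelation is the localization method of Chen and Eldan \cite{CE}, and
Lemma~\ref{lem.level} is a form of spectral independence \cite{ALO}. The CM chain
is an event-field dynamics in the sense of Chen, Ju, Miao, Yin and Zhang
\cite{CJMYZ}, who used that viewpoint for the SW dynamics of the Ising model in a
field. The differential inequality in Proposition~\ref{prop.mix} is in the spirit
of trickle-down arguments \cite{Oppenheim,AKV} and of the flow equations of
Brydges and Kennedy \cite{BK}. Lemma~\ref{lem.explore} adapts to a dependent field
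the exploration bounds of Benjamini, Kalai and Schramm \cite{BKS} and of O'Donnell
and Servedio \cite{ODS}. What is new, to our knowledge, is the ordering of the
frozen clusters by size and the induction over scales that it makes possible.

The plan of the paper is the following. Section~\ref{sec.alg} recalls the
algorithm and the autocorrelation times. Section~\ref{sec.trunc} introduces the
truncated models. Section~\ref{sec.static} contains the static estimates, and
Section~\ref{sec.dynamic} deduces the three results above.
Section~\ref{sec.discussion} lists some open questions.

\section{The Chayes--Machta algorithm and its autocorrelation times}\label{sec.alg}

In this section we fix the notation for the dynamics (Section~\ref{subsec.CM})
and for the quantities to be bounded (Section~\ref{subsec.obs}).

Let $(V,E)$ be the torus, so that $|E|=2L^2$. We write $d$ for the
$\ell^\infty$ distance, $B_m(x)=\{y:d(x,y)\le m\}$ and
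$\partial B_m(x)=\{y:d(x,y)=m\}$. The case $q=1$ being trivial, we put
$\eps=q-1$ and assume $0<\eps\le1$; then $1/2<p<3/5$. The letter $K$ denotes
absolute constants whose value may change from line to line. The phrase ``for
small $\eps$'' means for $\eps$ below an absolute constant.

\subsection{Chayes--Machta algorithm}\label{subsec.CM}

For $H\subseteq V$, let $\PP_H$ be independent bond percolation with parameter
$p$ on the subgraph induced by $H$. Let $\Cl(\omega)$ be the set of clusters of a
configuration $\omega$. We regard clusters as subgraphs, and isolated vertices
count as clusters. The random-cluster measure with free boundary conditions is
$\phi_H(\omega)\propto\PP_H(\omega)\,q^{|\Cl(\omega)|}$.

One CM step for $\phi_V$ has two parts. First, each cluster is independently
declared \emph{inactive} with probability $\eps/q$. We write $U$ for the set of
inactive clusters, and call the vertices outside them \emph{active}. Second, the
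edges with two active endpoints are resampled independently with parameter $p$.
The two parts sample the two conditional distributions of
\begin{equation}\label{eq.joint}
 \mu(\omega,U)\;\propto\;\PP_V(\omega)\,\eps^{|U|}\,\one\{U\subseteq\Cl(\omega)\} .
\end{equation}
The transition operator is therefore $Mf=\E[\,\E[f\,|\,U]\,|\,\omega]$. It is
self-adjoint and nonnegative on $L^2(\phi_V)$, and its Dirichlet form is
\begin{equation}\label{eq.dirichlet}
 \D(f)\;=\;\langle f,(1-M)f\rangle\;=\;\E\var(f\,|\,U).
\end{equation}

\subsection{Observables and autocorrelation times}\label{subsec.obs}

The spectral gap is $\gamma=\inf_f\D(f)/\var f$, and
$\texp=-1/\log(1-\gamma)\le1/\gamma$. For a nonconstant observable $h$, put
$\bar h=h-\E h$. Its integrated autocorrelation time is
\begin{equation}\label{eq.tint}
 \tint{h}\;=\;\frac12+\sum_{t\ge1}\frac{\langle\bar h,M^t\bar h\rangle}{\var h}
 \;=\;\frac12+\frac{\langle(1-M)^{-1}\bar h,\,M\bar h\rangle}{\var h}\;\le\;\frac1\gamma .
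\end{equation}

We consider the following observables:
\begin{itemize}
\item $\N$, the number of open edges;
\item $\Ep$, the number of edges whose endpoints lie in the same cluster;
\item for an integer $R\ge1$, the class $\HH_R$ of sums $h=\sum_{x\in V}h_x$ in
 which $|h_x|\le1$ and $h_x$ depends only on the edges inside $B_R(x)$.
\end{itemize}
Note that $\N/2\in\HH_1$, and that $\HH_R$ is preserved when the states of some
edges are fixed.

The observables $\N$ and $\Ep$ are linked by an identity. The difference
$\N-\E[\N\,|\,U]$ is the sum of $\omega_e-p$ over the edges with two active
endpoints. Given $\omega$, an edge is of this kind with probability $1/q$ if its
endpoints are connected, and with probability $1/q^2$ otherwise. The conditional
mean of the sum is thus $q^{-1}(\N-p\Ep)-pq^{-2}(|E|-\Ep)$. Hence, for every $f$,
\begin{equation}\label{eq.NE}
 q\,\E\cov(f,\N\,|\,U)\;=\;\cov(f,\N)-\frac{p\eps}{q}\cov(f,\Ep).
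\end{equation}

\section{Truncated random-cluster models}\label{sec.trunc}

We now define the measures that arise when the inactive clusters are partly
revealed (Section~\ref{subsec.stages}), and compute how covariances change during
the revelation (Section~\ref{subsec.interp}).

\subsection{Levels, stages and environments}\label{subsec.stages}

Let $n=\lfloor\log_2L\rfloor-3\ge1$. A \emph{polymer} $C$ is a nonempty connected
subgraph of the torus; we use the same letter for its vertex set. Its
\emph{level} is
\[
 \lev C\;=\;\min\bigl\{n,\ \lfloor\log_2(1+\diam C)\rfloor\bigr\}.
\]
For $k<n$, a \emph{$k$-block} is a nonempty subset of a square of
$2^{k+1}\times2^{k+1}$ vertices. An \emph{$n$-block} is any nonempty subset of
$V$. Every polymer of level $k$ is a $k$-block.

A \emph{stage} is a pair $(k,t)$ with $0\le k\le n$ and $0\le t\le\eps$. At this
stage polymers have activity
\[
 a(C)=\begin{cases}\eps&\text{if }\lev C<k,\\ t&\text{if }\lev C=k,\\
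 0&\text{if }\lev C>k.\end{cases}
\]
Stages are ordered lexicographically. The stages $(k,\eps)$ and $(k+1,0)$ have
the same activities.

An \emph{environment} is a pair $\env=(H,W)$ with $W\subseteq H\subseteq V$. It
gives each vertex one of three states: \emph{removed} (outside $H$), \emph{forced
active} (in $W$) or \emph{free} (in $H\setminus W$). We write $\env\setminus C$ for
the environment in which the vertices of $C$ are also removed. At a given stage,
define the probability measure
\begin{equation}\label{eq.trunc}
 \mu_\env(\omega,U)\;=\;\frac{\PP_H(\omega)}{Z(\env)}\,\prod_{C\in U}a(C)\;
 \one\{U\subseteq\Cl(\omega),\text{ no }C\in U\text{ meets }W\} .
\end{equation}
When $W=\emptyset$ we write $\mu_H$. At stage $(0,0)$ we have $Z\equiv1$ and
ordinary percolation. At stage $(n,\eps)$, $\mu_V$ is the measure \eqref{eq.joint}.

For a polymer $C$ all of whose vertices are free, put
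\begin{equation}\label{eq.pi}
 \pi_\env(C)\;=\;\PP_H(C\in\Cl)\,\frac{Z(\env\setminus C)}{Z(\env)} ,
\end{equation}
and put $\pi_\env(C)=0$ for all other polymers. Under $\PP_H$, given that $C$ is a
cluster, the rest of the configuration has law $\PP_{H\setminus C}$. The following
properties are immediate from this and \eqref{eq.trunc}.

\begin{itemize}
\item[(P1)] Let $\eta\sim\PP_V$ be independent of $U$. We may take $\omega$ to
 consist of the edges of $U$, together with the open edges of $\eta$ between active
 vertices of $H$.
\item[(P2)] For a polymer $C$ of free vertices,
 $\mu_\env(C\in U)=a(C)\pi_\env(C)$ and
 $\mu_\env(C\in\Cl)=(1+a(C))\pi_\env(C)$. Given either event, the rest has law
 $\mu_{\env\setminus C}$. At stage $(k,t)$,
 \begin{equation}\label{eq.dlogZ}
  \frac{\partial}{\partial t}\log Z(\env)\;=\;\sum_{\lev C=k}\pi_\env(C).
 \end{equation}
\item[(P3)] Given all the clusters that meet $W$, the rest has law $\mu_{H'}$,
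 where $H'$ is the set of remaining vertices.
\item[(P4)] Given the inactive clusters that meet a set $S$, the rest has law
 $\mu_{\env'}$. Here $\env'$ is obtained by removing those clusters and forcing the
 other vertices of $S\cap H$ to be active.
\item[(P5)] Let $i\le k$. Given the inactive clusters of level at least $i$, the
 rest has the law \eqref{eq.trunc} at stage $(i,0)$, with those clusters removed.
\end{itemize}

\subsection{An interpolation formula}\label{subsec.interp}

For a measure $\mu_H$ and a function $f$ of $\omega$, define the \emph{response}
of $f$ to a polymer $C$ in $H$ by
\[
 \Phi_f(C)\;=\;\E[f\,|\,C\in\Cl]-\E f .
\]

Let $(\omega,U)$ have law $\mu_H$ at stage $(k,t)$. Give each $C\in U$ an
independent label, uniform in $[0,a(C)]$. For $(j,s)\le(k,t)$, let
$\Upsilon_{j,s}$ consist of the inactive clusters of level greater than $j$, and
those of level $j$ with label greater than $s$. Thus $\Upsilon_{k,t}=\emptyset$ and
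$\Upsilon_{0,0}=U$. Write $\cov_{j,s}$, $\pi_{j,s}$ and $\Phi^{j,s}$ for the
quantities computed conditionally on $\Upsilon_{j,s}$.

\begin{lemma}\label{lem.interp}
Given $\Upsilon_{j,s}$, the rest of $(\omega,U)$ has law
$\mu_{H\setminus\Upsilon_{j,s}}$ at stage $(j,s)$. For any functions $f,h$ of
$\omega$, the quantity $\E\cov_{j,s}(f,h)$ is continuous along the stages, and
\begin{equation}\label{eq.interp}
 \frac{d}{ds}\,\E\cov_{j,s}(f,h)\;=\;
 \E\sum_{\lev C=j}\pi_{j,s}(C)\,\Phi^{j,s}_f(C)\,\Phi^{j,s}_h(C).
\end{equation}
\end{lemma}

\begin{proof}
With respect to Lebesgue measure on the labels, the labelled configuration has
density proportional to $\PP_H(\omega)$. Integrating out the unrevealed labels
gives the first claim.

By (P2), given $\Upsilon_{j,s}$, a polymer $C$ of level $j$ is an unrevealed
inactive cluster with probability $s\pi_{j,s}(C)$. Its label is then uniform in
$[0,s]$. So when $s$ is lowered to $s-ds$, the polymer $C$ alone is revealed with
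probability $\pi_{j,s}(C)\,ds+O(ds^2)$, and the conditional mean of $f$ then
changes by $\Phi_f^{j,s}(C)+O(ds)$. Several polymers are revealed with probability
$O(ds^2)$. If none is revealed, the mean changes by $O(ds)$. The law of total
covariance now gives \eqref{eq.interp}. Continuity between levels holds because
$\Upsilon_{j,\eps}=\Upsilon_{j+1,0}$ almost surely.
\end{proof}

\section{Analysis: Static quantities}\label{sec.static}

The aim of this section is to show that the truncated model at level $k$ is
weakly dependent at distances larger than $2^k$, in every environment. We first
state the one planar input that we need (Section~\ref{subsec.RSW}). We then carry
out the induction over scales (Section~\ref{subsec.induction}) and draw three
consequences (Section~\ref{subsec.conseq}).

\subsection{Crossing probabilities}\label{subsec.RSW}

Let $\mathcal A_m(x)$ be the event that no open path joins $B_m(x)$ to
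$\partial B_{2m}(x)$. We need a lower bound on its probability that is uniform in $q$.

\begin{proposition}\label{prop.RSW}
There is $c_0>0$ such that $\phi_H(\mathcal A_m(x))\ge c_0$ for all $q\in[1,2]$,
all finite $H\subset\Z^2$, all $x$ and all $m\ge1$.
\end{proposition}

\begin{proof}
Let $\mathcal C(u,v)$ be the event of a left-right open crossing of
$[-u,u]\times[-v,v]$. K\"ohler-Schindler and Tassion \cite[Theorem~1]{KST} proved
the following. For each $\rho\ge1$ there is a homeomorphism $\psi_\rho$ of $[0,1]$
such that
\[
 P[\mathcal C(\rho u,u)]\;\ge\;\psi_\rho\bigl(P[\mathcal C(u,\rho u)]\bigr)
 \qquad\text{for all }u\ge1,
\]
for every positively associated bond measure $P$ that is invariant under the
symmetries of $\Z^2$.

Let $\phi^0\preceq\phi^1$ be the free and wired infinite-volume measures. They are
invariant and positively associated, and at our value of $p$ they are dual to each
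other \cite[Chapters~4 and~6]{Grimmett}. So $\phi^1$ crosses every square with
probability at least $1/2$, and $\phi^1[\mathcal C(\rho u,u)]\ge\psi_\rho(1/2)$.
Apply this to the dual configuration under $\phi^0$, and combine four rectangles by
the FKG inequality. For $m$ larger than an absolute constant, this gives a dual
circuit between $B_m(x)$ and $\partial B_{2m}(x)$ with probability bounded below.
For smaller $m$ we close all edges of $B_{2m}(x)$, each of which is closed with
conditional probability at least $2/5$. Finally, $\phi_H\preceq\phi^0$, and
$\mathcal A_m(x)$ is decreasing.
\end{proof}

\begin{lemma}\label{lem.count}
Let $(P_H)$ be a family of bond measures, indexed by the subsets $H$ of a finite
part of $\Z^2$ or of the torus. Assume that under $P_H$, given that $C$ is a
cluster, the rest has law $P_{H\setminus C}$. Let $r=2^k$ with $k<n$, and let
$c\in(0,1]$. If $r\ge8$, assume that $P_H(\mathcal A_{r/8}(x))\ge c$ for all $H$ and
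$x$. Then the mean number of clusters of diameter at least $r-1$ that meet a given
$2r\times2r$ square is at most $64/c$.
\end{lemma}

\begin{proof}
For $r\le4$ the square has at most $64$ vertices. For $r\ge8$, put $m=r/8$ and
cover the square by $64$ balls $B_m(x)$. A cluster of diameter at least $r-1$ that
meets $B_m(x)$ must reach $\partial B_{2m}(x)$. Reveal the clusters of the vertices
of $B_m(x)$ one at a time. After each step the rest has a law in the family, so
with conditional probability at least $c$ no further cluster reaches
$\partial B_{2m}(x)$. The number that do therefore has mean at most
$\sum_{i\ge1}(1-c)^i\le1/c$.
\end{proof}

\subsection{Induction over scales}\label{subsec.induction}

Fix a stage $(k,t)$ with $k<n$, and put $r=2^k$. Let $S,S'$ be disjoint sets of
vertices. Choose an environment outside $S\cup S'$, two assignments of states on
$S$, and two on $S'$. These determine four environments $\env_{ij}$ with
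$i,j\in\{0,1\}$, where $i$ refers to $S$ and $j$ to $S'$. Put
\begin{equation}\label{eq.J}
 J\;=\;\log Z(\env_{11})-\log Z(\env_{10})-\log Z(\env_{01})+\log Z(\env_{00}),
\end{equation}
and let $I(S,S')$ be the maximum of $J$ over all these choices. Exchanging the two
assignments on $S$ reverses the sign of $J$, so $I(S,S')$ is also the maximum of
$|J|$. The function $I$ is symmetric and increasing. It is also subadditive in each
argument, since the states on a union of two sets can be changed in two steps.

By \eqref{eq.pi}, $I$ controls the dependence of $\pi$ on the environment. If
$\env$ and $\env'$ differ only on $S$, and $d(C,S)\ge2$, then
\begin{equation}\label{eq.ratio}
 e^{-I(C,S)}\,\pi_\env(C)\;\le\;\pi_{\env'}(C)\;\le\;e^{I(C,S)}\,\pi_\env(C).
\end{equation}
The quantity that we shall follow is
\begin{equation}\label{eq.delta}
 \delta(k,t)\;=\;\max\Bigl\{\bigl(d(S,S')/r\bigr)^6\,I(S,S'):\
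 S,S'\text{ are $k$-blocks with }d(S,S')\ge2r\Bigr\}.
\end{equation}
The vertices within distance $2^ir$ of a $k$-block can be covered by $K4^i$
$k$-blocks. Hence, by subadditivity, $\delta(k,t)\le1$ implies that
\begin{equation}\label{eq.Ifar}
 I(S,S')\le K\quad\text{for every $k$-block $S$ and every set $S'$ with }d(S,S')\ge2r .
\end{equation}

The induction has two halves. The first says that weak dependence makes large
clusters sparse.

\begin{lemma}\label{lem.sparse}
There are absolute constants $c_1>0$ and $A_0<\infty$ such that the following holds
for small $\eps$. Let $k<n$, $r=2^k$ and $\delta(k,t)\le1$. Then, at stage $(k,t)$:
\begin{itemize}
\item[(a)] If $r\ge8$ and $W\cap B_{5r}(x)=\emptyset$, then
 $\mu_{(H,W)}(\mathcal A_{r/8}(x))\ge c_1$.
\item[(b)] For every environment $\env$ and every $k$-block $Q$,
 \[
  \sum_{\lev C\ge k,\ C\cap Q\ne\emptyset}\pi_\env(C)\;\le\;A_0 .
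 \]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $\env=(H,W)$, $\mathcal A=\mathcal A_{r/8}(x)$, $B=B_{r/4}(x)$ and
$\Lambda=B_{5r}(x)$. Since $L\ge16r$, we may regard $\Lambda$ as a square in $\Z^2$.
We first compare $\mu_\env$ with $\mu_{H\cap\Lambda}$.

Let $U_B$ be the set of inactive clusters that meet $B$. They all lie in
$B_{3r}(x)$, and
\[
 \mu_\env(U_B=u)\;=\;\PP_H(u\subseteq\Cl)\,\prod_{C\in u}a(C)\;\frac{Z(\env_u)}{Z(\env)} .
\]
Here $\env_u$ is obtained by removing $u$ and forcing the rest of $B\cap H$ to be
active, so it differs from $\env$ only on $B_{3r}(x)$. Removing all vertices outside
$\Lambda$ turns $\env$ into $(H\cap\Lambda,\emptyset)$. This affects only the last
factor, and changes its logarithm by at most $I(B_{3r}(x),V\setminus\Lambda)$. By
\eqref{eq.Ifar} and subadditivity, that is at most $K$. By (P1), the conditional
probability of $\mathcal A$ given $U_B$ is the same in both environments. Therefore
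\[
 \mu_\env(\mathcal A)\;\ge\;e^{-K}\,\mu_{H\cap\Lambda}(\mathcal A).
\]

Under $\mu_{H\cap\Lambda}$, the law of $\omega$ is $\phi_{H\cap\Lambda}$ reweighted by
$\chi=\prod_{C\in\Cl}(1+a(C))/q$. Let $N$ be the number of clusters of level at least
$k$. Then $1\ge\chi\ge q^{-N}\ge1-\eps N$. Proposition~\ref{prop.RSW} and
Lemma~\ref{lem.count} give $\phi_{H\cap\Lambda}(N)\le K$. So for small $\eps$,
\[
 \mu_{H\cap\Lambda}(\mathcal A)\;\ge\;\phi_{H\cap\Lambda}(\chi\one_{\mathcal A})
 \;\ge\;c_0-K\eps\;\ge\;c_0/2 .
\]

(b) By (P2), the sum is at most the mean number of clusters of level at least $k$
that meet $Q$ and avoid $W$. By (P3) we may assume $W=\emptyset$. Now apply
Lemma~\ref{lem.count} to the family $(\mu_H)$, using (a) and (P2).
\end{proof}

Summing (b) over dyadic shells around a $k$-block $S$ gives, under the same
hypotheses,
\begin{equation}\label{eq.shell}
 \sum_{\lev C=k}\pi_\env(C)\,\bigl(1+d(C,S)/r\bigr)^{-6}\;\le\;K .
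\end{equation}
The second half of the induction says that sparse clusters of small activity cannot
create much dependence.

\begin{proposition}\label{prop.mix}
For small $\eps$, we have $\delta(k,t)\le1$ at every stage with $k<n$.
\end{proposition}

\begin{proof}
\emph{Step 1: change of scale.} A $(k+1)$-block is a union of at most four
$k$-blocks, and the stages $(k,\eps)$ and $(k+1,0)$ have the same activities. So for
$k+1<n$,
\begin{equation}\label{eq.rescale}
 \delta(k+1,0)\;\le\;16\cdot2^{-6}\,\delta(k,\eps)\;=\;\tfrac14\,\delta(k,\eps).
\end{equation}

\emph{Step 2: growth within one level.} We claim that whenever $\delta(k,t)\le1$,
the right derivative of $\delta(k,\cdot)$ at $t$ is at most an absolute constant.

The function $\delta(k,\cdot)$ is the maximum of finitely many smooth functions
$D^6J$, where $D=d(S,S')/r\ge2$. It thus suffices to prove $dJ/dt\le KD^{-6}$ for
blocks $S,S'$ and environments $\env_{ij}$ that attain the maximum at time $t$. For
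these we have $J=I(S,S')$. Write $\pi_{ij}=\pi_{\env_{ij}}$. By \eqref{eq.dlogZ},
\begin{equation}\label{eq.dJ}
 \frac{dJ}{dt}\;=\;\sum_{\lev C=k}\bigl(\pi_{11}-\pi_{10}-\pi_{01}+\pi_{00}\bigr)(C).
\end{equation}
For each $C$ put $u=d(C,S)/r$ and $u'=d(C,S')/r$. Since $\diam C<2r$, we have
$D\le u+u'+2$. In particular, $D\le3\max(u,u')$ if $\max(u,u')\ge2$. There are three
cases.

(i) \emph{Both $u\ge2$ and $u'\ge2$.} We may assume that the vertices of $C$ are
free, since otherwise all four terms vanish. Write
\[
 \pi_{10}(C)=e^{\lambda}\pi_{00}(C),\qquad
 \pi_{01}(C)=e^{\lambda'}\pi_{00}(C),\qquad
 \pi_{11}(C)=e^{\lambda+\lambda'+\kappa}\pi_{00}(C).
\]
By \eqref{eq.ratio}, $|\lambda|\le u^{-6}$ and $|\lambda'|\le(u')^{-6}$. By
\eqref{eq.pi}, $\kappa=J_C-J$, where $J_C$ is the quantity \eqref{eq.J} for the four
environments $\env_{ij}\setminus C$. These are an admissible choice in the definition
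of $I(S,S')$. Since $J$ is maximal, it follows that $\kappa\le0$. The contribution of
$C$ is therefore at most
\[
 (e^{\lambda}-1)(e^{\lambda'}-1)\,\pi_{00}(C)\;\le\;4(uu')^{-6}\pi_{00}(C)
 \;\le\;KD^{-6}\bigl(u^{-6}+(u')^{-6}\bigr)\pi_{00}(C).
\]
By \eqref{eq.shell} these terms sum to at most $KD^{-6}$.

(ii) \emph{Exactly one of $u,u'$ is less than $2$,} say $u$. By \eqref{eq.ratio},
\[
 |\pi_{i1}(C)-\pi_{i0}(C)|\;\le\;2(u')^{-6}\pi_{i0}(C)\;\le\;KD^{-6}\pi_{i0}(C)
 \qquad(i=0,1).
\]
By \eqref{eq.shell}, the sum of $\pi_{i0}(C)$ over the polymers with $u<2$ is at most
$K$. The total is again at most $KD^{-6}$.

(iii) \emph{Both $u<2$ and $u'<2$.} This requires $D<6$. The sum of
$\pi_{11}(C)+\pi_{00}(C)$ over these polymers is at most $K$ by \eqref{eq.shell},
hence at most $6^6KD^{-6}$.

This proves the claim.

\emph{Step 3: conclusion.} We have $\delta(0,0)=0$. Suppose that
$\delta(k,0)\le1/4$. By Step~2, $\delta(k,t)\le1/4+K\eps$ for as long as
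$\delta(k,\cdot)$ has stayed at most $1$. For small $\eps$ this bound is at most
$1/2$, so by continuity it holds on all of $[0,\eps]$. Then \eqref{eq.rescale} gives
$\delta(k+1,0)\le1/4$, and the induction continues.
\end{proof}

From now on $\eps$ is small. Thus \eqref{eq.Ifar}, \eqref{eq.shell} and
Lemma~\ref{lem.sparse} hold at every stage with $k<n$.

\subsection{Three consequences}\label{subsec.conseq}

First we extend the bound on the density of large clusters to the top level.

\begin{lemma}\label{lem.density}
There is an absolute constant $A$ such that, at every stage $(k,t)$, for every
environment $\env$ and every $k$-block $Q$,
\[
 \sum_{\lev C=k,\ C\cap Q\ne\emptyset}\pi_\env(C)\;\le\;A .
\]
\end{lemma}

\begin{proof}
Only $k=n$ remains. Let $N$ count the clusters of level $n$ that avoid $W$. The torus
is covered by $256$ $(n-1)$-blocks. So at stage $(n,0)$, Lemma~\ref{lem.sparse}(b) for
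$(n-1,\eps)$ gives $\E N\le A_1:=256A_0$ in every environment. By repeated use of
(P2), the $i$th factorial moment of $N$ is at most $A_1^i$.

The ratio of the values of $Z(\env)$ at stages $(n,t)$ and $(n,0)$ is
$\E(1+t)^N\ge1$, where the expectation is taken at stage $(n,0)$. By
\eqref{eq.dlogZ}, at stage $(n,t)$ we therefore have
\[
 \sum_{\lev C=n}\pi_\env(C)\;\le\;\frac{d}{dt}\,\E(1+t)^N\;\le\;A_1e^{tA_1}.
\]
This is at most $eA_1$ for small $\eps$.
\end{proof}

Next we show that the clusters of a single level fluctuate at most like a Poisson
process, up to a constant.

\begin{lemma}\label{lem.level}
Under $\mu_H$ at any stage $(k,t)$, for all functions $g$ and $f$,
\begin{align}
 \var\Bigl(\sum_{\lev C=k}g(C)\,\one\{C\in\Cl\}\Bigr)
 &\;\le\;K\sum_{\lev C=k}\pi_H(C)\,g(C)^2, \label{eq.poisson}\\
 \sum_{\lev C=k}\pi_H(C)\,\Phi_f(C)^2&\;\le\;K\var f. \label{eq.bessel}
\end{align}
\end{lemma}

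\begin{proof}
Put $\rho_H=(1+t)\pi_H$. By (P2), for $C,C'$ of level $k$,
\[
 \cov\bigl(\one\{C\in\Cl\},\one\{C'\in\Cl\}\bigr)
 =\rho_H(C)\,\one\{C=C'\}+\rho_H(C)\bigl[\rho_{H\setminus C}(C')-\rho_H(C')\bigr].
\]
The last term is symmetric in $C$ and $C'$. Since
$2|g(C)g(C')|\le g(C)^2+g(C')^2$, inequality \eqref{eq.poisson} follows once we show
\[
 \sum_{\lev C'=k}\bigl|\pi_{H\setminus C}(C')-\pi_H(C')\bigr|\;\le\;K .
\]
For $k=n$ this is immediate from Lemma~\ref{lem.density}. For $k<n$, put $r=2^k$. The
terms with $d(C,C')<2r$ sum to at most $K$, by \eqref{eq.shell} in each of the two
environments. Each other term is at most $2(d(C,C')/r)^{-6}\pi_H(C')$ by
\eqref{eq.ratio}, and \eqref{eq.shell} applies again.

For \eqref{eq.bessel}, let $x$ be its left side and let
$F=\sum_{\lev C=k}\Phi_f(C)\one\{C\in\Cl\}$. Then $\cov(f,F)=(1+t)x$ and
$\var F\le Kx$. The Cauchy--Schwarz inequality gives $x^2\le Kx\var f$.
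\end{proof}

Finally we bound the probability of a long \emph{active path}, meaning an open path
all of whose vertices are active.

\begin{lemma}\label{lem.arm}
There is an absolute constant $c_2\in(0,1/2]$ such that, at every stage $(k,t)$, for
all $H$, $x$ and $1\le\ell\le u\le2^k$,
\[
 \mu_H\bigl(\text{an active path joins }B_\ell(x)\text{ to }\partial B_u(x)\bigr)
 \;\le\;K(\ell/u)^{c_2}.
\]
\end{lemma}

\begin{proof}
Consider the multiples $i$ of $6$ with $8\ell\le2^i\le u/2$. There are at least
$\frac16\log_2(u/\ell)-K$ of them, and they satisfy $3\le i<k$. The path must cross
each annulus
\[
 \mathsf A_i=\{y:\ 2^{i-3}\le d(x,y)\le2^{i-2}\}.
\]
We examine these annuli from the outside inwards, using the representation (P1).

Before examining $\mathsf A_i$, condition on the inactive clusters of level at least
$i$, on the inactive clusters that meet the larger annuli, and on $\eta$ inside those
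annuli. This information increases as $i$ decreases, and it determines which of the
larger annuli are crossed by active paths. By (P4) and (P5), the remaining inactive
clusters are distributed as at stage $(i,0)$, in an environment whose forced-active
vertices lie in the larger annuli. Those annuli are at distance at least $8\cdot2^i$
from $x$. Moreover, $\eta$ is still unconditioned inside $B_{2^{i-2}}(x)$.

Lemma~\ref{lem.sparse}(a) now shows that, with conditional probability at least $c_1$,
no open path of unremoved vertices crosses $\mathsf A_i$. In that case no active path
does. Multiplying over $i$ proves the lemma.
\end{proof}

\section{Analysis: Dynamic quantities}\label{sec.dynamic}

We now return to the CM dynamics. We bound the spectral gap
(Section~\ref{subsec.gap}) and compare it with the size of the largest cluster
(Section~\ref{subsec.OS}). We then estimate the response of a sum of local functions
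to a large cluster (Sections~\ref{subsec.explore} and~\ref{subsec.response}), and use
this to bound the integrated autocorrelation times (Section~\ref{subsec.int}).

\subsection{Dynamic critical exponent $z_{\rm exp}$}\label{subsec.gap}

\begin{proof}[Proof of Theorem~\ref{thm.gap}]
Apply Lemma~\ref{lem.interp} to the measure \eqref{eq.joint}, which is $\mu_V$ at stage
$(n,\eps)$. Put $v(k,t)=\E\var_{k,t}f$. Then $v(n,\eps)=\var f$, and $v(0,0)=\D(f)$ by
\eqref{eq.dirichlet}. Inequality \eqref{eq.bessel} holds for every $H$, so it applies
to each conditional measure. With \eqref{eq.interp} it gives
$\partial v/\partial t\le K_1v$ for an absolute constant $K_1$. Hence
\begin{equation}\label{eq.gronwall}
 \E\var_{k,t}f\;\le\;e^{K_1\eps(k+1)}\,\D(f)\qquad\text{at every stage }(k,t).
\end{equation}
Take $(k,t)=(n,\eps)$ and use $n+1\le\log_2L$. This gives $\gamma\ge L^{-K_0\eps}$ with
$K_0=K_1/\log2$.
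\end{proof}

\begin{remark}
The value of $p$ entered this proof only through Proposition~\ref{prop.RSW}, which
persists when $p$ is lowered. The same bound on the gap therefore holds for every
$p\le\sqrt q/(1+\sqrt q)$. It also holds on every induced subgraph of the torus, with
free boundary conditions.
\end{remark}

\subsection{Failure of the Ossola--Sokal conjecture}\label{subsec.OS}

\begin{proof}[Proof of Corollary~\ref{cor.OS}]
Let $u=\lfloor\sqrt L/4\rfloor$, so that $1\le u\le2^n$. Given $\omega$, the cluster of
a vertex $x$ is active with probability $1/q\ge1/2$. Lemma~\ref{lem.arm} at stage
$(n,\eps)$ thus gives $\phi_V(x\leftrightarrow\partial B_u(x))\le Ku^{-c_2}$. If a
cluster has more than $(2u+1)^2$ vertices, then each of its vertices $x$ is connected
to $\partial B_u(x)$. Hence
\[
 C_1\;\le\;(2u+1)^2+KL^2u^{-c_2}\;\le\;KL^{2-c_2/2}.
\]
By Theorem~\ref{thm.gap}, $\gamma^{-1}C_1/L^2\le KL^{K_0\eps-c_2/2}$. This is at most
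$KL^{-c_2/4}$ when $\eps\le c_2/(4K_0)$. The case $q=1$ follows by continuity in $q$ at
fixed $L$.
\end{proof}

\subsection{An exploration inequality}\label{subsec.explore}

The next lemma says that a function which can be computed by looking at few places
correlates weakly with a sum of local terms.

Fix a measure $\mu_H$ at a stage $(j,s)$ with $s>0$, and put $\ell=2^j$. If $j<n$,
partition the torus into rectangular \emph{cells} with side lengths in $[\ell,2\ell)$.
If $j=n$, let $V$ be the only cell. In either case the cells are $j$-blocks.

We use the representation (P1). An \emph{exploration} knows $\eta$ from the start and
queries distinct cells one after another. A query returns the inactive clusters that
meet the cell. The choice of the next cell, and the decision to stop, may depend on
$\eta$ and on the previous answers. Let $\nu$ be the number of queries.

\begin{lemma}\label{lem.explore}
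Let $F$ be a function of $\omega$ that is determined by $\eta$ and the answers to an
exploration. Suppose that
$\sum_{\lev C=j,\,C\cap b\ne\emptyset}\pi_H(C)g(C)^2\le X$ for every cell $b$. Then
\[
 \Bigl|\sum_{\lev C=j}\pi_H(C)\,g(C)\,\Phi_F(C)\Bigr|
 \;\le\;K\Bigl(\frac{X\;\E\nu\;\var F}{s}\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Attach each polymer of level $j$ to one of the cells that it meets. Let $Y_b$ and
$\zeta_b$ be the sums of $g(C)$ and of $|g(C)|$ over the inactive clusters attached to
$b$, and put $Y=\sum_bY_b$. By (P2), the sum in the lemma equals $\cov(F,Y)/s$.

Let $\G_m$ be generated by $\eta$ and the first $m$ answers, and let $\G_\infty$ be the
final $\sigma$-field. Since $F$ is $\G_\infty$-measurable, it suffices to prove
\begin{equation}\label{eq.goal}
 \var\E[Y\,|\,\G_\infty]\;\le\;KsX\,\E\nu .
\end{equation}
By (P4), given $\G_m$, the undiscovered inactive clusters are distributed as in an
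environment $\env_m$. It is obtained by removing the discovered clusters and forcing the
rest of the queried cells to be active. Put $[b,b']=1+d(b,b')/\ell$, and call two cells
\emph{close} if $d(b,b')<10\ell$.

\emph{Step 1: the effect of one query.} If the $(m+1)$st query is $b'$, we claim that
\begin{equation}\label{eq.onequery}
 \var\bigl(\E[Y_b\,|\,\G_{m+1}]\ \big|\ \G_m\bigr)\;\le\;K\,[b,b']^{-12}\;\E[\zeta_b^2\,|\,\G_m].
\end{equation}
This is trivial if $b$ and $b'$ are close. Otherwise $j<n$, and the query discovers no
polymer attached to $b$. It changes the environment only within distance $2\ell$ of
$b'$. That region is a union of at most $K$ $j$-blocks, each at distance at least
$d(b,b')-4\ell\ge\frac35d(b,b')$ from every polymer $C$ attached to $b$. By
\eqref{eq.ratio} and Proposition~\ref{prop.mix}, each $\pi_{\env_m}(C)$ changes by a
relative amount at most $K[b,b']^{-6}$. So the conditional mean of $Y_b$ changes by at
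most $K[b,b']^{-6}\,\E[\zeta_b\,|\,\G_m]$. This proves \eqref{eq.onequery}.

\emph{Step 2: summation.} We have $\sum_b[b,b']^{-6}\le K$. By \eqref{eq.onequery} and
the Minkowski and Cauchy--Schwarz inequalities, the conditional variance of the
$(m+1)$st increment of the martingale $\E[Y\,|\,\G_m]$ is at most
$K\sum_b[b,b']^{-6}\,\E[\zeta_b^2\,|\,\G_m]$. This martingale starts at $\E Y$, because
$\eta$ is independent of $U$. Each cell is queried at most once, and the $(m+1)$st query
is $\G_m$-measurable. Hence
\begin{equation}\label{eq.summed}
 \var\E[Y\,|\,\G_\infty]\;\le\;K\sum_{b,b'}[b,b']^{-6}\;
 \E\bigl[\zeta_b^2\,\one\{b'\text{ is queried}\}\bigr].
\end{equation}

\emph{Step 3: decoupling.} Fix $b$ and $b'$. Let $\sigma$ be the first time at which the
next query is either $b'$ or a cell close to $b$. At time $\sigma$ no polymer $C$
attached to $b$ has been discovered, and the environment is unchanged at distances less
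than $6\ell$ from each of them. By \eqref{eq.ratio} and \eqref{eq.Ifar}, it follows that
$\pi_{\env_\sigma}(C)\le K\pi_H(C)$. (If $j=n$, the environment is not changed at all.)

Expand $\zeta_b^2$ and use $2|g(C)g(C')|\le g(C)^2+g(C')^2$. By (P2), and
Lemma~\ref{lem.density} in the environments $\env_\sigma\setminus C$,
\[
 \E[\zeta_b^2\,|\,\G_\sigma]\;\le\;(1+sA)\sum_{C\text{ attached to }b}
 s\,\pi_{\env_\sigma}(C)\,g(C)^2\;\le\;KsX
 \qquad\text{on }\{\sigma<\infty\}.
\]
If $b'$ is queried, then $\sigma<\infty$. So the expectation in \eqref{eq.summed} is at
most
\[
 KsX\Bigl(\Pr(b'\text{ is queried})+\sum_{b''\text{ close to }b}\Pr(b''\text{ is queried})\Bigr).
\]
Summing over $b$ and $b'$ gives \eqref{eq.goal}.
\end{proof}

\subsection{Response of local sums to a large cluster}\label{subsec.response}

Fix $R$. Let $X_k$ be the supremum of
\begin{equation}\label{eq.X}
 \sum_{\lev C=k,\ C\cap Q\ne\emptyset}\pi_H(C)\,\Phi_h(C)^2
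\end{equation}
over all stages $(k,t)$, sets $H$, $k$-blocks $Q$ and observables $h\in\HH_R$. It is
finite because $|h|\le L^2$. A sum of weakly dependent terms over a $k$-block has
variance of order $4^k$. We show that the large clusters explain only a polynomially
small part of this.

\begin{proposition}\label{prop.response}
For small $\eps$, we have $X_k\le KR^4\,2^{(2-c_2/2)k}$ for $0\le k\le n$.
\end{proposition}

\begin{proof}
Fix $(k,t)$, $H$, $Q$ and $h$. Put $r=2^k$, and let $x$ be the sum \eqref{eq.X}. Call the
polymers that appear in it \emph{candidates}, and define
\[
 F\;=\;\sum_{C\text{ a candidate}}\Phi_h(C)\,\one\{C\in\Cl\}.
\]
Then $\cov(F,h)=(1+t)x\ge x$, and $\var F\le Kx$ by \eqref{eq.poisson}. Integrating
\eqref{eq.interp} gives
\begin{equation}\label{eq.split}
 x\;\le\;\bigl|\E\cov(F,h\,|\,U)\bigr|+\sum_{j=0}^k\int
 \E\,\Bigl|\sum_{\lev C=j}\pi_{j,s}(C)\,\Phi_h^{j,s}(C)\,\Phi_F^{j,s}(C)\Bigr|\,ds ,
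\end{equation}
where $s$ runs over $[0,\eps]$ for $j<k$ and over $[0,t]$ for $j=k$. We bound each term by
computing $F$ with few queries.

\emph{Step 1: the exploration.} Let $\Lambda$ be the set of vertices within distance $3r$
of $Q$ if $k<n$, and let $\Lambda=V$ if $k=n$. This set contains every candidate and all
its neighbors, and it lies in a square of side $16r$. Let $\Gamma$ be the grid of vertices
having a coordinate in $r\Z\cap[0,L)$. Every vertex is within distance $r$ of $\Gamma$. A
candidate has diameter at least $r-1$, so one of its coordinates takes $r$ consecutive
values, and therefore it meets $\Gamma$. Let $\Sigma$ be the set of active vertices that
are joined to $\Gamma\cap\Lambda$ by an active path in $\Lambda$.

Condition on $\Upsilon_{j,s}$, and use the cells of side about $\ell=2^j$. If $j=k$, query
all the cells that meet $\Lambda$. There are at most $K$ of them, and the answers
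determine $F$.

If $j<k$, the inactive clusters of level $k$ are already known. Query the cells that meet
$\Gamma\cap\Lambda$. Then keep querying any new cell that contains a neighbor in $\Lambda$
of a vertex known to lie in $\Sigma$. At the end we know $\Sigma$ and its open edges. The
active clusters that are candidates are exactly the components of $\Sigma$ that are
candidates. So $F$ is determined.

\emph{Step 2: the number of queries.} We average over $\Upsilon_{j,s}$ as well, so that
$(\omega,U)$ has its original law $\mu_H$ at stage $(k,t)$. Suppose that a cell at distance
$u\ge3\ell$ from $\Gamma$ is queried, and let $y$ be one of its vertices. Then an active
path joins $B_{3\ell}(y)$ to $\partial B_u(y)$. By Lemma~\ref{lem.arm}, this has
probability at most $K(\ell/u)^{c_2}$. For $u\ge\ell$, at most $Kru/\ell^2$ cells meet
$\Lambda$ and lie within distance $u$ of $\Gamma$. Summing over dyadic values of $u$
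between $\ell$ and $r$, we obtain
\begin{equation}\label{eq.queries}
 \E\nu\;\le\;K(r/\ell)^{2-c_2}.
\end{equation}
This bound also holds for $j=k$. The same count with single vertices in place of cells
gives $\E|\Sigma|\le Kr^{2-c_2}$.

\emph{Step 3: the integrals in \eqref{eq.split}.} Given $\Upsilon_{j,s}$, the observable
$h$ still belongs to $\HH_R$, and the conditional measure has no forced-active vertices. So
Lemma~\ref{lem.explore} applies with $g=\Phi_h^{j,s}$ and $X=X_j$. Average over
$\Upsilon_{j,s}$ using the Cauchy--Schwarz inequality and $\E\var_{j,s}F\le\var F\le Kx$.
Since $\int_0^\eps s^{-1/2}ds=2\sqrt\eps$, the $j$th integral is at most
\[
 K\sqrt{\eps\,x\,X_j}\;2^{(1-c_2/2)(k-j)} .
\]

\emph{Step 4: the first term in \eqref{eq.split}.} Given $U$, the edges between active
vertices are independent. We can find $\Sigma$ and its open edges, and hence $F$, by
examining at most $4|\Sigma|$ edges one at a time. Each examination changes the conditional
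mean of $h$ by at most $2(2R+1)^2$. The resulting martingale thus has variance at most
$KR^4\,\E[\,|\Sigma|\;|\,U]$. By the Cauchy--Schwarz inequality,
\[
 \bigl|\E\cov(F,h\,|\,U)\bigr|\;\le\;KR^2\bigl(\E|\Sigma|\;\var F\bigr)^{1/2}
 \;\le\;KR^2\sqrt x\;2^{(1-c_2/2)k}.
\]

\emph{Step 5: the recursion.} Put $y_k=R^{-2}\,2^{-(1-c_2/2)k}X_k^{1/2}$. Insert Steps~3
and~4 in \eqref{eq.split}, divide by $\sqrt x$, and take the supremum. This gives
\[
 y_k\;\le\;K_2\Bigl(1+\sqrt\eps\sum_{j=0}^ky_j\Bigr)
\]
with an absolute constant $K_2$. If $K_2\sqrt\eps\le1/2$, the term $j=k$ can be absorbed on
the left, and induction yields $y_k\le2K_2(1+2K_2\sqrt\eps)^k$. For small $\eps$ this is at
most $2K_2\,2^{c_2k/4}$, which is the assertion.
\end{proof}

\subsection{Dynamic critical exponents $z_{\rm int}$}\label{subsec.int}

\begin{proof}[Proof of Theorem~\ref{thm.int}]
Work under the measure \eqref{eq.joint}. Let $h\in\HH_R$, and let $f$ be arbitrary. The
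torus is covered by $KL^24^{-k}$ $k$-blocks. So Proposition~\ref{prop.response} gives, for
every value of $\Upsilon_{k,t}$,
\[
 \sum_{\lev C=k}\pi_{k,t}(C)\,\Phi^{k,t}_h(C)^2\;\le\;KR^4L^2\,2^{-c_2k/2}.
\]
By \eqref{eq.bessel} and \eqref{eq.gronwall},
\[
 \E\sum_{\lev C=k}\pi_{k,t}(C)\,\Phi^{k,t}_f(C)^2\;\le\;Ke^{K_1\eps k}\,\D(f).
\]
Integrate \eqref{eq.interp} and use the Cauchy--Schwarz inequality. For small $\eps$ the
decay in the first bound beats the growth in the second, and we obtain
\begin{equation}\label{eq.key}
\begin{split}
 \bigl|\cov(f,h)-\E\cov(f,h\,|\,U)\bigr|
 &\;\le\;K\eps R^2L\sqrt{\D(f)}\;\sum_{k\ge0}2^{-c_2k/4}e^{K_1\eps k/2}\\
 &\;\le\;K\eps R^2L\sqrt{\D(f)} .
\end{split}
\end{equation}
Given $U$, the observable $h$ is a function of at most $2L^2$ independent edges, each of
which changes it by at most $2(2R+1)^2$. Thus $\D(h)\le KR^4L^2$, and
\begin{equation}\label{eq.easy}
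 \bigl|\E\cov(f,h\,|\,U)\bigr|\;\le\;\sqrt{\D(f)\,\D(h)}\;\le\;KR^2L\sqrt{\D(f)} .
\end{equation}

Now take $f=(1-M)^{-1}\bar h$, so that $\D(f)=\cov(f,h)$. Then \eqref{eq.key} and
\eqref{eq.easy} give $\sqrt{\D(f)}\le KR^2L$. By \eqref{eq.tint} and \eqref{eq.key},
\[
 \bigl(\tint{h}-\tfrac12\bigr)\var h\;=\;\langle f,M\bar h\rangle
 \;=\;\cov(f,h)-\E\cov(f,h\,|\,U)\;\le\;K\eps R^4L^2 .
\]
This proves \eqref{eq.local}.

For $\Ep$, rewrite \eqref{eq.NE} as
\[
 \frac{p\eps}{q}\cov(f,\Ep)\;=\;\bigl[\cov(f,\N)-\E\cov(f,\N\,|\,U)\bigr]
 -\eps\,\E\cov(f,\N\,|\,U).
\]
Apply \eqref{eq.key} and \eqref{eq.easy} with $h=\N/2$. The factors of $\eps$ cancel,
leaving $|\cov(f,\Ep)|\le KL\sqrt{\D(f)}$ for every $f$. The choice
$f=(1-M)^{-1}(\Ep-\E\Ep)$ gives
\[
 \bigl(\tint{\Ep}+\tfrac12\bigr)\var\Ep\;=\;\D(f)\;\le\;KL^2 .
\]

It remains to bound the variances from below. Both $\N$ and $\Ep$ are sums of $2L^2$
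increasing indicators. Each indicator equals $1$ if its edge is open, which has probability
at least $1/3$. It equals $0$ if a given endpoint of the edge is isolated, which has
probability at least $(2/5)^4$. By the FKG inequality all the covariances are nonnegative.
So $\var\N$ and $\var\Ep$ are at least $L^2/K$, and the theorem follows.
\end{proof}

\begin{remark}
Taking $f=h=\N/2$ in \eqref{eq.key} and \eqref{eq.easy} gives $\var\N\le KL^2$. So the
specific heat is bounded for $q\le q_0$, as the Li--Sokal bound and Theorem~\ref{thm.int}
together require.
\end{remark}

\section{Discussion}\label{sec.discussion}

We have shown that, in two dimensions and for $q$ in an interval to the right of $1$,
\[
 z_{\mathrm{int},\N}=z_{\mathrm{int},\Ep}=0,\qquad 0\le z_{\rm exp}\le K_0(q-1).
\]
Garoni \emph{et al.}\ \cite{GOPS} conjectured a threshold $q_\star$ below which the energy
has no critical slowing-down. Our results prove that this regime extends strictly beyond
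$q=1$. They also show that the size of the largest cluster gives no lower bound of the form
\eqref{eq.OS} there. Three questions remain open.

1) We expect that $z_{\rm exp}=0$ as well, but we have not proved it. Our bound loses a
factor $e^{K_1(q-1)}$ at every level, because it allows each level to explain a fixed
fraction of all the remaining variance. For sums of local functions,
Proposition~\ref{prop.response} shows that these fractions decay with the level. Its proof
uses a bound on the response that is uniform in space, and a general observable need not
satisfy such a bound.

2) The argument is perturbative in $q-1$ and does not locate $q_\star$. The simulations
suggest $q_\star\approx1.6$, while the Li--Sokal bound rules out bounded autocorrelation
times only where the specific heat diverges. It would be interesting to know whether
$\tint{\Ep}$ is in fact bounded for all $q<2$.

3) Planarity was used only in Proposition~\ref{prop.RSW}. A version of that estimate in
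three dimensions, uniform in $q$ near $1$, would be the natural starting point for treating
the three-dimensional simulations of \cite{Deng} by the same method.

\end{document}
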